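\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbf D}
\newcommand{\Rec}{\mathcal R}
\newcommand{\I}{\mathcal I}
\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}
\newcommand{\bW}{\mathbf W}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bv}{\mathbf v}
\newcommand{\bff}{\mathbf f}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\la}{\lessapprox}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Im}{\operatorname{Im}}

\title[Scalar electrodynamics in three dimensions]{Global well-posedness of the Langevin dynamic of scalar electrodynamics in three dimensions}
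\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Langevin dynamic of the three-dimensional Abelian-Higgs model, constructed locally in time by Chandra, Chevyrev, Hairer, and Shen, does not blow up and obeys uniform-in-time bounds modulo large gauge transformations. The argument builds on the covariant stochastic objects of Bringmann and Cao. Where the magnetic field is weak, we use the damping by the cubic term. Where it is strong, the Landau gap forces the scalar field to follow a covariant stochastic object, whose current averages out.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Regularity structures \cite{H14,BHZ19,CH16,BCCH21} produce local solutions for a large class of subcritical singular SPDEs. Whether these solutions exist for all times is a separate question, and each answer so far has used a mechanism specific to the equation.
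\begin{enumerate}[label=(\roman*)]
\item For the $\Phi^4_3$-model, the mechanism is the damping by the cubic term \cite{MW17,MW20}. Chevyrev and Gubinelli \cite{CG25} extended it to a general class of equations whose deterministic part is coercive.
\item For the two-dimensional Navier-Stokes equations, it is the energy estimate \cite{HR24,HZ24}.
\item For scalar equations, one can use comparison principles. The generalized parabolic Anderson and KPZ equations are now understood in the whole subcritical regime \cite{ES26,SS26}.
\end{enumerate}

For gauge theories, the progress has been in two dimensions, where local solutions were constructed in \cite{S21,CCHS22}. Chevyrev and Shen \cite{CS23} globalized the pure Yang-Mills dynamic with the help of its invariant measure. Bringmann and Cao \cite{BC24} treated the Abelian-Higgs model by a PDE argument, in which they introduced stochastic objects adapted to a large background connection. Bringmann, Cao, Hairer, and Zhao \cite{BCHZ26} recently obtained global solutions and an invariant measure for the non-Abelian Yang-Mills-Higgs model. Other recent approaches to the two-dimensional Abelian measure can be found in \cite{BCCKM26,He26}.

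In three dimensions, Chandra, Chevyrev, Hairer, and Shen \cite{CCHS24} constructed the Yang-Mills-Higgs dynamic up to a possible finite-time blow-up, and showed that one choice of renormalization makes it gauge covariant (see also \cite{CS26}). They left open whether blow-up occurs. Without a scalar field, the Abelian equation is linear; its lattice approximations are studied in \cite{CQS26}. To our knowledge, the literature contains no global result for an interacting three-dimensional gauge theory.

In this article, we settle the question for the group $U(1)$ acting on a complex scalar field, that is, for scalar electrodynamics. Formally, the equations are
\begin{equation}\tag{$\mathrm{SAH}_3$}\label{SAH}
\begin{cases}
\partial_t A=\Delta A-\Im(\bar\phi\,\D_A\phi)+\xi,\\
\partial_t\phi=\D_A^2\phi-i(\operatorname{div}A)\phi-|\phi|^2\phi+\zeta,
\end{cases}
\end{equation}
where $\D_A=\nabla+iA$ and $\D_A^2=\sum_{j=1}^3(\partial_j+iA_j)^2$. The Euclidean field theory behind \eqref{SAH} was studied by Ba{\l}aban \cite{B82} and King \cite{K86}. We make no use of it.

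\begin{theorem}[Informal version]
The stochastic Abelian-Higgs equations on the three-dimensional torus have global solutions. Up to large gauge transformations, these solutions stay bounded in probability as $t\to\infty$.
\end{theorem}

\subsection{Setting}

Let $\T^3=\R^3/\Z^3$. Let $\xi$ and $\zeta$ be independent space-time white noises on $\R\times\T^3$ with values in $\R^3$ and $\mathbb C$, and let $(\mathcal F_t)$ be their filtration. We write $\xi^\delta,\zeta^\delta$ for their convolutions with a non-anticipative, spatially symmetric mollifier at scale $\delta$. For $U=(A,\phi)$, define $N=(N_A,N_\phi)$ by
\begin{equation}\label{eq:N}
\begin{aligned}
N_A(U)&=-\Im(\bar\phi\nabla\phi)-A|\phi|^2+m_AA,\\
N_\phi(U)&=2iA\cdot\nabla\phi-|A|^2\phi-|\phi|^2\phi+m_\phi\phi.
\end{aligned}
\end{equation}
The renormalized version of \eqref{SAH} is
\begin{equation}\label{eq:smooth}
(\partial_t-\Delta)U^\delta=N(U^\delta)+(C_A^\delta A^\delta,C_\phi^\delta\phi^\delta)+(\xi^\delta,\zeta^\delta),\qquad U^\delta(0)=U_0,
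\end{equation}
where $C^\delta_A,C^\delta_\phi$ are the BPHZ constants. The mass $m_\phi\in\R$ is arbitrary. The constant $m_A$ is the gauge covariant value, called $\check C$ in \cite[Theorem 6.1]{CCHS24}.

Let $\mathcal S$ be the state space of \cite[Section 2.3]{CCHS24}, a metric space of distributions which contains all smooth fields. For $U_0\in\mathcal S$, \cite[Theorem 1.7]{CCHS24} shows that $U^\delta$ converges in probability to an $\mathcal S$-valued process $U$ on a maximal interval $[0,T_*)$, with $T_*>0$. We call $U$ the solution of \eqref{SAH}.

A real function $g$ for which $e^{ig}$ is periodic acts on fields by
\[
U^g=(A^g,\phi^g):=(A+\nabla g,e^{-ig}\phi).
\]
The transformations $g_n(x)=-2\pi n\cdot x$, $n\in\Z^3$, are symmetries of the dynamic and shift the mean of $A$. We therefore measure the solution by
\[
\tn{U}_t:=\inf_{n\in\Z^3}\|U^{g_n}\|_{\mathcal C^{-1/2-\kappa}([t-1,t])},
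\]
where the parabolic H\"older norm is defined in Subsection \ref{sec:test}.

\subsection{Main result}

\begin{theorem}[Abelian-Higgs equations in three dimensions]\label{thm:main}
Let $m_\phi\in\R$, $\kappa>0$, and $U_0\in\mathcal S$.
\begin{enumerate}[label=(\roman*)]
\item (Global existence) Almost surely, $T_*=\infty$.
\item (Uniform-in-time bounds) There are a constant $c>0$, an almost surely finite random variable $\mathcal M$, and a non-negative process $\mathcal Y$ such that
\[
\tn{U}_t\le e^{-ct}\mathcal M+\mathcal Y(t)\quad\text{for all }t\ge2,
\qquad
\sup_{t\ge2}\E\big[\mathcal Y(t)^p\big]\le C_p\quad\text{for all }p\ge1.
\]
The constants $c$ and $C_p$ do not depend on $U_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\alph*)]
\item No smallness is assumed, and $m_\phi$ may have either sign.
\item The exponent $-\frac12-\kappa$ is the regularity of the linear equation. Since $\operatorname{curl}A$ is gauge invariant, (ii) bounds it in $\mathcal C^{-3/2-\kappa}$ without any infimum.
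\item The solution is global in the DeTurck gauge of \eqref{SAH} itself. It is never restarted in another gauge.
\end{enumerate}
\end{remark}

\subsection{Overview of the argument}

Write the first equation as $(\partial_t-\Delta)A=\xi-J$, where $J$ is the renormalized current. If the magnetic field $\operatorname{curl}A$ has size $b$, then the equation is perturbative, in a suitable local gauge, below the length $b^{-1/2}$. At this length, the noise alone makes $\phi$ of size $b^{1/4}$ and $J$ of size $b$. The natural bound on the current is thus exactly linear in $b$, and any power loss in it allows for blow-up.

Existing methods do not avoid such a loss. The frequency cut-off in \cite{BC24} is a large power of the size of the data, which is affordable there because two-dimensional divergences are logarithmic. The coercivity assumed in \cite{CG25} fails, since every constant magnetic field is locally a stationary solution of the deterministic equation.

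We use a continuity argument with a large parameter $L$. Let $\bar A$ be the average of $A$ at length $L^{-1}$. We assume that $\nabla^2\bar A$ and the averaged current are bounded by $L^3$, and that $\phi$ has size at most $L$. The field strength $b=|\operatorname{curl}\bar A|$ then ranges between $0$ and $O(L^3)$. We improve the bounds on $J$ and $\phi$ by a power of $L$, distinguishing two regimes.

\subsubsection{Weak fields}
If $b\lesssim L^{2+}$, the mollified solution almost solves the deterministic equation. The maximum principle for $|\phi|^2$ does not see the connection, and it gives $|\phi|\lesssim L^{1-}$ and hence $|J|\lesssim L^{3-}$. The combination of mollification and the maximum principle is due to Moinat and Weber \cite{MW20}, and the reduction to small noise by scaling is in the spirit of \cite{CG25}.

\subsubsection{Strong fields}
If $b\ge L^{2+}$, the magnetic field is nearly constant over many magnetic lengths $b^{-1/2}$. Locally, $A$ is then gauge equivalent to a small perturbation of a linear connection $B$. Here we use the key idea of Bringmann and Cao \cite{BC24}. We compare $\phi$ with a \emph{covariant stochastic object}
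\[
(\partial_t-\D_B^2)X=\zeta,
\]
and we estimate $X$ and its current uniformly in $B$ through diamagnetic bounds on the heat kernel.

Three further observations make this idea work in three dimensions. First, $-\D_B^2$ has the spectral gap $b$, so $\phi$ forgets its past and agrees with $X$ to leading order. This is a dynamical form of the destruction of superconductivity by strong fields \cite{GP99}. Second, the expected current of $X$ and its counterterms are odd about the zero of $B$. An even average removes them, and what remains is a small fluctuation. Third, polynomially many gauges and linear connections suffice, and the noise has the same law in each gauge. A union bound therefore replaces the independence of $B$ and $\zeta$ used in \cite{BC24}, and the usual BPHZ model can be used in every patch.

\subsection{Further discussion}

Theorem \ref{thm:main} provides the a priori bound needed for a stochastic quantization of the model. We do not construct an invariant measure here, nor do we compare the long-time behavior with the measure of \cite{K86}. The proof uses commutativity in an essential way: the equation for $A$ is a forced linear heat equation, and the gauge transformations preserving the DeTurck gauge are deterministic.

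\section{Preliminaries}

\subsection{Parameters}

We fix
\[
\eta=10^{-4},\qquad\theta=10^{-3}\eta,\qquad0<\kappa\le10^{-2}\theta,\qquad\gamma=\tfrac74,\qquad\gamma'=\tfrac14-\kappa.
\]
It suffices to prove Theorem \ref{thm:main} for such $\kappa$. A large constant $T$ is fixed in Subsection \ref{sec:local}. Throughout, $L\ge L_0$ is a dyadic number and $\nu>0$ is small. We write
\[
a\lesssim a'\ \text{ if }\ a\le Ca',\qquad\qquad a\la a'\ \text{ if }\ a\le CL^{C\nu}a',
\]
where $C$ does not depend on $L$, $\nu$, or the solution. Only finitely many exponents $C\nu$ occur. At the end, we choose $\nu$ so that they are all below $\kappa$, and then we take $L_0$ large.

\subsection{Test functions and the heat kernel}\label{sec:test}

Distributions on $\T^3$ are identified with periodic ones. For $z=(t,x)$, let $|z|=\max(|t|^{1/2},|x|)$ and
\[
Q_\lambda(z)=(t-\lambda^2,t]\times\{y:|y-x|<\lambda\}.
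\]
A \emph{test function on $Q_\lambda(z)$} is a function $\varphi\in C^\infty(\R^4)$ which vanishes outside $Q_\lambda(z)$ and satisfies $|\partial_t^j\partial_x^k\varphi|\le\lambda^{-5-2j-|k|}$ for $j+|k|\le10$. Taking the supremum over these $\varphi$, we set
\[
[u]_\lambda(z)=\sup_\varphi|\langle u,\varphi\rangle|,\qquad[u]_{\lambda,Q}=\sup_{z\in Q}[u]_\lambda(z).
\]
The norm of $\mathcal C^{-\alpha}(I)$ is the supremum of $\lambda^\alpha[u]_\lambda(z)$ over $\lambda\le1$ and $Q_\lambda(z)\subseteq I\times\R^3$. A partition of unity gives
\begin{equation}\label{eq:pu}
[u]_{\lambda'}(z)\lesssim[u]_{\lambda,Q_{\lambda'}(z)}\qquad\text{for }\lambda\le\lambda'.
\end{equation}

Let $p$ be the heat kernel on $\R^3$. Let $\chi$ be a smooth cut-off which is even in $x$, equals one for $|z|\le\frac18$, and vanishes for $|z|\ge\frac14$. Define
\[
K_\lambda(t,x)=p(t,x)\chi(t/\lambda^2,x/\lambda),\qquad
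\varrho_\lambda=\delta_0-(\partial_t-\Delta)K_\lambda,\qquad
k_\lambda=K_\lambda-K_{\lambda/2}.
\]
Then $\varrho_\lambda$ is even in $x$ and has integral one. Both $\varrho_\lambda(z-\cdot)$ and $\lambda^{-2}k_\lambda(z-\cdot)$ are constant multiples of test functions on $Q_\lambda(z)$, and so are their rescaled derivatives. For all distributions $u$ and $f$,
\begin{equation}\label{eq:dec}
u=\varrho_\lambda*u+\sum_{\mu\in\lambda2^{-\mathbb N_0}}k_\mu*(\partial_t-\Delta)u,
\qquad
[k_\mu*f]_\lambda(z)\lesssim\mu^2[f]_{\lambda+\mu}(z).
\end{equation}

\subsection{Local theory and gauge covariance}\label{sec:local}

We use the regularity structure generated by \eqref{eq:N}, in which the noise symbols $\Xi=(\Xi_A,\Xi_\phi)$ have degree $-\frac52-\kappa$. We write $\I$ for abstract integration, $\mathbf x$ for the spatial monomials, $(\Pi,\Gamma)$ for a model, and $\Rec$ for reconstruction. The kernel realizing $\I$ is non-anticipative, compactly supported, even in $x$, and equal to $p$ near the origin.

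Fields are described by elements of $\mathcal D^\gamma$ with values in the span of the polynomials and the symbols $\I\tau$. The lowest degree is then $-\frac12-\kappa$. For such $\bU$, the nonlinearity $N(\bU)$ lies in $\mathcal D^{\gamma'}$ and has lowest degree $-2-2\kappa$. We say that $\bv\in\mathcal D^\gamma_{\mathrm{loc}}$ \emph{has source} $\bff\in\mathcal D^{\gamma'}_{\mathrm{loc}}$ on an open set if, on that set,
\[
(\partial_t-\Delta)\Rec\bv=\Rec\bff
\quad\text{and}\quad
\bv-\I\bff\ \text{ is polynomial modulo degrees }\ge\gamma.
\]

The following facts summarize the local theory of \cite[Sections 5 and 6]{CCHS24}, which rests on \cite{H14,BHZ19,CH16,BCCH21}. They are all that we use about \eqref{SAH}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The BPHZ lifts of $(\xi^\delta,\zeta^\delta)$ converge in probability to a stationary model $Z(\xi,\zeta)$. On bounded time intervals, its norm has moments of all orders. Its restriction to $[s,\infty)$ depends only on the noise after time $s-C$, for a constant $C$.
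\item\label{L2} The solution $U$ is adapted. On $(0,T_*)\times\T^3$, we have $U=\Rec\bU$, where $\bU$ is modelled on $Z(\xi,\zeta)$ and has source $\Xi+N(\bU)$.
\item\label{L3} If $0<s<T_*<\infty$, then the $\mathcal D^\gamma$-norm of $\bU$ on $[s,T_*)\times\T^3$ is infinite.
\item\label{L4} Let $g$ be a smooth deterministic gauge transformation with $\partial_tg=\Delta g$. Almost surely, $U^g$ is the solution with data $U_0^{g(0)}$ and noise $(\xi,e^{-ig}\zeta)$, and it has the same lifetime.
\end{enumerate}
Fact \ref{L3} is the usual continuation criterion. A finite norm bounds the difference of $U$ and the stochastic convolution in $C_t\mathcal C_x^{-3\kappa}$, so the solution can be restarted. Fact \ref{L4} is \cite[Theorem 6.1]{CCHS24}, which is also recalled in \cite[Section 1]{CS26}. That theorem says that the gauge transform of \eqref{eq:smooth} and the equation driven by the mollification of the rotated noise converge in probability to the same limit. For $U(1)$, its evolution equation for the gauge transformation reduces to $\partial_tg=\Delta g$.

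In particular, \ref{L2} and \ref{L3} hold for a modelled distribution $\bU^g$ based on $Z(\xi,e^{-ig}\zeta)$, and this model has the same law as $Z(\xi,\zeta)$. We define the current by
\begin{equation}\label{eq:J}
J:=\xi-(\partial_t-\Delta)A=-\Rec N_A(\bU^g).
\end{equation}
The second identity holds for every $g$ in \ref{L4}, because $\nabla g$ solves the heat equation.

We now fix $T\ge20$ with two properties. The model on $[s-4,\infty)$ is independent of $\mathcal F_{s-T/2}$, and
\begin{equation}\label{eq:T}
\|e^{t\Delta}f\|_{L^\infty(\T^3)}\le2^{-5}\|f\|_{L^\infty(\T^3)}\qquad\text{for }t\ge T/2\text{ and mean-zero }f.
\end{equation}

\subsection{Modelled distributions at a fixed scale}

In this subsection, the model has norm at most $L^\nu$ on a unit neighborhood of the region considered, and $\rho\le L^{-1}$. Let $|\tau|_\beta$ be the size of the component of degree $\beta$, and set $\|\tau\|_{(\rho)}=\sum_\beta\rho^\beta|\tau|_\beta$. For $\bff\in\mathcal D^\sigma$, $\sigma>0$, define
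\[
\|\bff\|_\rho(z)=\sup_{w\in Q_\rho(z)}\|\bff(w)\|_{(\rho)}
+\rho^\sigma\sup_{w\ne w'\in Q_\rho(z)}\ \sup_{\beta<\sigma}\frac{|\bff(w)-\Gamma_{ww'}\bff(w')|_\beta}{|w-w'|^{\sigma-\beta}},
\]
and let $\|\bff\|_{\rho,Q}=\sup_{z\in Q}\|\bff\|_\rho(z)$. This is the usual $\mathcal D^\sigma$-norm after rescaling $Q_\rho(z)$ to unit size, which does not increase the norm of the model. The multiplication, differentiation, and reconstruction theorems \cite[Theorem 4.7, Proposition 5.28, Lemma 6.7]{H14} therefore give
\begin{gather}
\|\bff_1\bff_2\|_\rho\la\|\bff_1\|_\rho\|\bff_2\|_\rho,\qquad\|\nabla\bv\|_\rho\lesssim\rho^{-1}\|\bv\|_\rho,\label{eq:prod}\\
[\Rec\bff-\Pi_z\bff(z)]_\lambda(z)\la(\lambda/\rho)^\sigma\|\bff\|_\rho(z),\qquad
[\Rec\bff]_\lambda(z)\la(\rho/\lambda)^\alpha\|\bff\|_\rho(z).\label{eq:rec}
\end{gather}
Here $\lambda\le\rho$, the lowest degree of $\bff$ is $-\alpha\le0$, and the products are of the types in \eqref{eq:N}.

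No values of $\bff$ in the future of $z$ enter \eqref{eq:rec}. To see this, split the test function by a Whitney partition of the open cylinder. Since it vanishes at the boundary, the pieces of size $d\lambda$ gain a factor $d^3$, which beats the worst degree $-\frac52-\kappa$. This uses only eight derivatives of the test function.

Joining two points by a chain of boundedly many short steps, we also obtain
\begin{equation}\label{eq:cover}
\|\bff\|_{2\rho}(z)\la\|\bff\|_{\rho,Q_{2\rho}(z)}.
\end{equation}

\begin{lemma}[Interior Schauder estimate]\label{lem:schauder}
If $\bv$ has source $\bff$ near the closure of $Q_{10\rho}(z)$, then
\[
\|\bv\|_\rho(z)\la\rho^2\|\bff\|_{\rho,Q_{8\rho}(z)}+[\Rec\bv]_{\rho,Q_{8\rho}(z)}.
\]
\end{lemma}

Related estimates appear in \cite{MW20,CG25}. We prove this version in Appendix \ref{app}.

\begin{lemma}[From distributional to modelled bounds]\label{lem:reg}
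Let $C$ be a large constant, and let $\bv$ have source $\bff$ near the closure of $Q_{2C\rho}(z)$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that, on $Q_{C\rho}(z)$ and for all $\lambda\le\rho$,
\[
\lambda[\Rec\bv]_\lambda\la L^{-\theta}
\qquad\text{and}\qquad
\lambda^3\|\bff\|_\lambda\la L^{-\theta}+(\lambda\|\bv\|_\lambda)^2+(\lambda\|\bv\|_\lambda)^3.
\]
Then $\rho\|\bv\|_\rho(z)\la L^{-\theta}$.
\item Let $a\ge1$. Suppose that, on $Q_{C\rho}(z)$,
\[
\|\bv\|_\rho\le L^3,\qquad[\Rec\bv]_\rho\la a,\qquad\rho^2\|\bff\|_\rho\la a+L^{-\theta}\|\bv\|_\rho.
\]
Then $\|\bv\|_\rho(z)\la a$.
\end{enumerate}
\end{lemma}

For $\bv=\bU^g$, the condition on $\bff$ in (i) always holds, by \eqref{eq:prod} and $\lambda^3\|\Xi\|_\lambda\lesssim\lambda^{1/2-\kappa}$.

\begin{proof}
For (i), let $\rho_j=2^{-j}\rho$. Let $Q^0=\{z\}$ and $Q^j=Q_{20(\rho-\rho_j)}(z)$ for $j\ge1$, and set $\Theta_j=\rho_j\|\bv\|_{\rho_j,Q^j}$. If $w\in Q^j$, then $Q_{9\rho_j}(w)\subseteq Q^{j+1}$. Lemma \ref{lem:schauder} and \eqref{eq:cover} thus give
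\[
\Theta_j\le\mathsf C\big(L^{-\theta}+\Theta_{j+1}^2+\Theta_{j+1}^3\big),\qquad1\le\mathsf C\la1.
\]
Since $8\mathsf C^2L^{-\theta}\le1$, the bound $\Theta_j\le2\mathsf CL^{-\theta}$ passes from $j+1$ to $j$. It holds for large $j$, because $\bv$ has finite norm and hence $\Theta_j=O(\rho_j^{1/2-\kappa})$. It therefore holds for $j=0$.

For (ii), Lemma \ref{lem:schauder} gives $\|\bv\|_\rho(w)\la a+L^{-\theta}\|\bv\|_{\rho,Q_{8\rho}(w)}$. We iterate this $\lceil3/\theta\rceil$ times.
\end{proof}

\section{The covariant heat kernel}\label{sec:kernel}

Let $z_1=(t_1,x_1)$, let $F\in\R^3\setminus\{0\}$, and set
\begin{equation}\label{eq:B}
b=|F|,\qquad B(x)=\tfrac12F\times(x-x_1).
\end{equation}
Then $\operatorname{curl}B=F$, $\operatorname{div}B=0$, and $\D_B^2=\Delta+2iB\cdot\nabla-|B|^2$. The fundamental solution of $\partial_t-\D_B^2$ on $\R^3$ is given by Mehler's formula, see e.g. \cite{AHS78}. For $z=(t,x)$ and $w=(t',y)$, it reads $p_B(z;w)=e^{-iB(y)\cdot(x-y)}h(z-w)$, where
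\[
h(t,x)=\frac{\mathbf 1_{t>0}}{(4\pi t)^{3/2}}\,\frac{bt}{\sinh(bt)}\exp\Big(-\frac{|x_\parallel|^2}{4t}-\frac b4\coth(bt)|x_\perp|^2\Big).
\]
Here $x_\parallel$ and $x_\perp$ are the components parallel and orthogonal to $F$.

We have $\max(b,t^{-1})\le b\coth(bt)\le b+t^{-1}$ and $|\D_Bp_B(z;w)|\le(|\nabla h|+b|x-y|h)(z-w)$. The factor $bt/\sinh(bt)$ absorbs all powers of $bt$. Hence, uniformly in $F$,
\begin{equation}\label{eq:dia}
|p_B(z;w)|\le p(z-w)\lesssim|z-w|^{-3},\qquad|\D_Bp_B(z;w)|\lesssim|z-w|^{-4}.
\end{equation}
The first inequality is the diamagnetic inequality. The formula also exhibits the Landau gap. Scaling to $b=1$ and using $t+|x|^2/t\gtrsim|z|$ for $|z|\ge1$, we find
\begin{equation}\label{eq:gap}
|\partial_t^j\partial_x^kh(z)|\lesssim_{j,k}b^{(3+2j+|k|)/2}e^{-c\sqrt b|z|}\qquad\text{for }\sqrt b|z|\ge1.
\end{equation}

\begin{lemma}[Localization by the Landau gap]\label{lem:landau}
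Let $R=b^{-1/2}L^\theta$ and $\rho=b^{-1/2}L^{-2\theta}$, and let $z=(t,x)$ satisfy $|x-x_1|\lesssim R$. If $(\partial_t-\D_B^2)\psi=E$ near the closure of $Q_{3R}(z)$, then
\[
[\psi]_\rho(z)\lesssim L^{15\theta}\rho^2[E]_{\rho,Q_{2R}(z)}+L^{-10}[\psi]_{\rho,Q_{2R}(z)}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a test function on $Q_\rho(z)$. For $w=(t',y)$, define
\[
v(w)=\int\varphi(z')p_B(z';w)\,dz'=\int\varphi(w+u)e^{-iB(y)\cdot u_x}h(u)\,du,
\]
where $u_x$ is the spatial part of $u$. Then $(-\partial_{t'}-\D_{-B}^2)v=\varphi$, and $v$ vanishes for $t'\ge t$. Let $\chi_R$ be a cut-off at scale $R$ which equals one for $|w-z|\le R/2$ and vanishes for $|w-z|\ge R$. Integration by parts gives
\[
\langle\psi,\varphi\rangle=\langle E,\chi_Rv\rangle+\langle\psi,\widetilde v\rangle,\qquad\widetilde v=[\partial_{t'}+\D_{-B}^2,\chi_R]v.
\]

On $Q_R(z)$, we differentiate the second formula for $v$. A derivative of the phase costs $b|u_x|\lesssim bR\le\rho^{-1}$. The integral of $h$ over a time interval of length $\rho^2$ is at most $\rho^2$. Therefore $|\partial_t^j\partial_x^k(\chi_Rv)|\lesssim\rho^{-3-2j-|k|}$ for $j+|k|\le10$. A partition of unity writes $\rho^{-2}\chi_Rv$ as a sum of $O((R/\rho)^5)=O(L^{15\theta})$ bounded multiples of test functions at scale $\rho$. This gives the first term.

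The function $\widetilde v$ is supported where $R/2\le|w-z|\le R$. There we differentiate the first formula for $v$ and use \eqref{eq:gap}. The same partition now yields $|\langle\psi,\widetilde v\rangle|\lesssim L^Ce^{-cL^\theta}[\psi]_{\rho,Q_{2R}(z)}$.
\end{proof}

\section{Covariant stochastic heat equation}

With $B$ as in \eqref{eq:B}, we define the covariant stochastic object
\begin{equation}\label{eq:X}
X(z)=\int_{\R^4}p_B(z;w)\chi(w-z_1)\zeta(w)\,dw.
\end{equation}
It solves $(\partial_t-\D_B^2)X=\zeta$ on $\mathcal O=\{|z-z_1|<\frac18\}$. The next proposition is our counterpart of \cite[Section 5]{BC24}.

\begin{proposition}[Covariant stochastic object]\label{prop:X}
Almost surely, $X=\Rec\bX$ on $\mathcal O$, where $\bX$ is modelled on $Z(\xi,\zeta)$ and has source
\[
\Xi_\phi+2iB\cdot\nabla\bX-|B|^2\bX.
\]
Let $\bJ_X=\Im(\overline\bX\,\D_B\bX)$ and $J_X=\Rec\bJ_X$. For $q\ge1$, and uniformly in $F$, $z_1$, and $\mu\le\frac1{20}$,
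\begin{align}
\Big\|\sup_{\lambda,\,|z-z_1|\le1/20}\lambda^{1/2+\kappa}[X]_\lambda(z)\Big\|_{L^q(\Omega)}&\lesssim_q1,\label{eq:X1}\\
\big\|\varrho_\mu*J_X(z_1)\big\|_{L^q(\Omega)}&\lesssim_q\mu^{-2}.\label{eq:X2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: The lift.} Multiply $X$ by a spatial cut-off which equals one for $|x-x_1|\le\frac13$ and vanishes for $|x-x_1|\ge\frac25$. Since $X$ is smooth away from the support of the noise, the periodized product solves a linear equation on $\T^3$ with smooth coefficients and zero data at time $t_1-1$. Its forcing is $\chi(\cdot-z_1)\zeta$ plus a smooth function. The corresponding linear fixed point problem \cite[Theorem 7.8]{H14} defines $\bX$.

The same construction applies to $\zeta^\delta$ and its BPHZ model, and gives $X^\delta$, $\bX^\delta$, and $J_X^\delta$. By continuity in the model and the smooth forcing, $J_X^\delta\to J_X$ in probability on $\mathcal O$. We need no quantitative bound from this step.

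\emph{Step 2: The linear object.} The parabolic dimension is five, so \eqref{eq:dia} implies
\begin{equation}\label{eq:cov}
\begin{aligned}
\int|p_B(z;w)||p_B(z';w)|\,dw&\lesssim|z-z'|^{-1},\\
\int|\D_Bp_B(z;w)||\D_Bp_B(z';w)|\,dw&\lesssim|z-z'|^{-3}.
\end{aligned}
\end{equation}
Hence $\E|\langle X,\varphi\rangle|^2\lesssim\lambda^{-1}$ whenever $\varphi$ is bounded by $\lambda^{-5}$ and supported in a set of diameter $O(\lambda)$. Since $X$ is Gaussian, Kolmogorov's criterion for random distributions gives \eqref{eq:X1}.

\emph{Step 3: The resonant part of the current.} On $\mathcal O$, the non-polynomial part of $\bX^\delta(z)$ is generated from $\I\Xi_\phi$ by the maps $\tau\mapsto\I(2iB\cdot\nabla\tau)$ and $\tau\mapsto-\I(|B|^2\tau)$, where $B$ stands for $B(x)\mathbf 1+\frac12F\times\mathbf x$. It thus consists of symbols with one noise and deterministic coefficients. In each term, the total number of spatial derivatives, factors $\mathbf x$, and factors $B(x)$ is even. In the terms of $\bJ_X^\delta(z)$ with two noises, this number is odd, because of the additional $\D_B$.

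The noise is centered, so BPHZ renormalization does not affect symbols with fewer than two noises. For a symbol $\tau$ with two noises, it changes $(\Pi_z\tau)(z)$ by a deterministic constant. By reflection symmetry, this constant vanishes if the number of spatial derivatives and factors $\mathbf x$ in $\tau$ is odd. The surviving terms therefore contain an odd number of factors $B(x)$. We conclude that
\[
J_X^\delta=\Im\big(\overline{X^\delta}\,\D_BX^\delta\big)+c^\delta,
\]
where $c^\delta$ is deterministic and odd in $x-x_1$.

Let $\iota(t,x)=(t,2x_1-x)$. Since $B\circ\iota=-B$, we have $\D_B(f\circ\iota)=-(\D_Bf)\circ\iota$. It follows that $X^\delta\circ\iota$ has the same law as $X^\delta$, and that $\E\Im(\overline{X^\delta}\,\D_BX^\delta)$ is odd in $x-x_1$ as well. As $\varrho_\mu$ is even, $Y^\delta:=\varrho_\mu*J_X^\delta(z_1)$ has mean zero.

\emph{Step 4: The non-resonant part of the current.} By Step 3, $Y^\delta$ lies in the second homogeneous Wiener chaos. Its kernel is obtained by mollifying
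\[
k(w,w')=\chi(w-z_1)\chi(w'-z_1)\int\varrho_\mu(z_1-z)\,\overline{p_B(z;w)}\,\D_Bp_B(z;w')\,dz
\]
in both variables. Young's inequality and \eqref{eq:cov} give
\[
\E|Y^\delta|^2\lesssim\|k\|_{L^2}^2\lesssim\iint\frac{|\varrho_\mu(z_1-z)||\varrho_\mu(z_1-z')|}{|z-z'|^4}\,dz\,dz'\lesssim\mu^{-4}.
\]
Hypercontractivity and Fatou's lemma now yield \eqref{eq:X2}.
\end{proof}

\section{Covariant estimates for the scalar field and the current}\label{sec:cov}

\subsection{Probabilistic and continuity hypotheses}

For $s>0$ and $n\in\Z^3$, let $\mathcal G(L,s,n)$ be the set of functions
\[
g(t,x)=-2\pi(n+m)\cdot x+\sum_{k\in\{0,1\}^3\setminus\{0\}}e^{-4\pi^2|k|^2(t-s)}\big(a_k\cos(2\pi k\cdot x)+a_k'\sin(2\pi k\cdot x)\big),
\]
where $m\in\Z^3$ and $a_k,a_k'\in\Z$ have modulus at most $L^5$. All of them solve the heat equation. We only use countably many values of $s$, so we may assume that \ref{L4} holds for all these $g$ at once. We also set
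\[
\lambda_*=L^{-3/2+\theta/2}.
\]

\begin{hypothesis}[Probabilistic hypothesis]
The event $\mathcal E(L,s,n)$ is defined by the following conditions.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\|\xi\|_{\mathcal C^{-5/2-\kappa}([s-T,s+T])}\le L^\nu$.
\item\label{P2} For all $g\in\mathcal G(L,s,n)$, the model $Z(\xi,e^{-ig}\zeta)$ has norm at most $L^\nu$ on $[s-4,s+T+1]$.
\item\label{P3} Let $g\in\mathcal G(L,s,n)$, let $F\in\Z^3$ with $0<|F|\le L^4$, and let $z_1\in(L^{-20}\Z)^4$ with $t_1\in[s-2,s+T]$. Then the object \eqref{eq:X} built from $e^{-ig}\zeta$ has the lift of Proposition \ref{prop:X} and satisfies
\[
[X]_\lambda(z)\le L^\nu\lambda^{-1/2-\kappa}\quad\text{for }\lambda,|z-z_1|\le\tfrac1{20},
\qquad
|\varrho_{\lambda_*}*J_X(z_1)|\le L^{3-\theta+\nu}.
\]
\end{enumerate}
\end{hypothesis}

\begin{lemma}\label{lem:prob}
If $n$ is $\mathcal F_{s-T/2}$-measurable, then $\mathbb P(\mathcal E(L,s,n)^c)\le C_qL^{-q}$ for all $q\ge1$, uniformly in $s$ and $n$.
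\end{lemma}

\begin{proof}
Condition \ref{P1} does not involve $n$. For fixed $n$, the other two conditions are independent of $\mathcal F_{s-T/2}$. We may therefore assume that $n$ is deterministic. By periodicity, there are $O(L^C)$ conditions. Each $e^{-ig}\zeta$ is a white noise independent of $\xi$, and $\lambda_*^{-2}=L^{3-\theta}$. The claim follows from \ref{L1}, Proposition \ref{prop:X}, Markov's inequality with a high moment, and a union bound.
\end{proof}

Let $\bar A=\bar A_L:=\varrho_{1/L}*A$. In \ref{H3} below, $y$ is the spatial integration variable.

\begin{hypothesis}[Continuity hypothesis]
We say that $\mathcal H_L$ holds at a time $t\in(L^{-2},T_*)$ if, for all $z=(t,x)$,
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $|\nabla^2\bar A(z)|\le L^3$,
\item\label{H2} $[J]_\lambda(z)\le L^3(L\lambda)^{-5/2}$ for all $\lambda\le L^{-1}$,
\item\label{H3} $[e^{i\bar A(z)\cdot y}\phi]_\lambda(z)\le\lambda^{-3/5}$ for all $\lambda\le L^{-5/3}$.
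\end{enumerate}
\end{hypothesis}

The main estimate of this section is that \ref{H2} and \ref{H3} improve themselves.

\begin{proposition}[Improved bounds]\label{prop:improve}
Let $\mathcal E(L,s,n)$ hold, and let $\bar t\in[s,s+T]$ satisfy $2L^{-1}\le\bar t<T_*$. Suppose that $\mathcal H_L$ holds on $[\bar t-L^{-1},\bar t\,]$ and that $\|\bar A(\bar t)-2\pi n\|_{L^\infty}\le2L^4$. Then \ref{H2} and \ref{H3} hold at time $\bar t$ with an extra factor $L^{-\theta/2}$ on their right-hand sides.
\end{proposition}

The assumptions of this proposition are in force for the rest of the section. Its proof is given in Subsection \ref{sec:proofimprove}.

\subsection{Ansatz}

We have $(\partial_t-\Delta)\bar A=\varrho_{1/L}*(\xi-J)$, and $\nabla\bar A$ has mean zero. Hence \ref{P1}, \ref{H1}, and \ref{H2} imply
\begin{equation}\label{eq:Abar}
|\partial_t\bar A|+|\nabla\bar A|+|\nabla^2\bar A|\lesssim L^3.
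\end{equation}
By \eqref{eq:dec}, for $\lambda\le L^{-1}$ and times in $[\bar t-\frac1{2L},\bar t\,]$,
\begin{equation}\label{eq:Ahigh}
[A-\bar A]_\lambda\lesssim\sum_{\mu\le1/L}\mu^2[\xi-J]_{\lambda+\mu}
\la L^{1/2}\lambda^{-1/2}+\lambda^{-1/2-\kappa}\lesssim L^{2/5}\lambda^{-3/5}.
\end{equation}

Fix a base point $z_0=(t_0,x_0)$ with $\bar t-9L^{-2}\le t_0\le\bar t$. We attach the following data to it.

Let $F\in\Z^3$ be a lattice point closest to $\operatorname{curl}\bar A(z_0)$. Let $z_1\in(L^{-20}\Z)^4\cap Q_{2L^{-10}}(z_0)$, and define $b=b(z_0)$ and $B$ by \eqref{eq:B}, now allowing $F=0$. Note that $b\lesssim L^3$.

The Hessian of $\cos(2\pi k\cdot(x-x_0))$ at $x_0$ is $-4\pi^2k\otimes k$, and these matrices span the symmetric ones. We can thus choose integers $a_k,a_k'=O(L^3)$ so that $\nabla^2g(z_0)$ cancels the symmetric part of $\nabla\bar A(z_0)$ up to $O(1)$. We then choose $m=O(L^4)$ so that $\nabla g(z_0)=-\bar A(z_0)+O(1)$. This defines $g\in\mathcal G(L,s,n)$. Our Ansatz is
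\[
A^g=B+W.
\]

We say that an estimate holds \emph{within distance $R$} if it holds on $Q_{CR}(z_0)$ for every fixed $C$, with constants depending on $C$. We always have $R\le L^{-1+2\eta}$, so these cylinders lie in the range of \eqref{eq:Ahigh}.

\begin{lemma}[Bounds in the local gauge]\label{lem:gauge}
Let $L^{-5/3}\le R\le L^{-1+2\eta}$ and $bR\le L^{5/3}$. Within distance $R$, we have $|B|\lesssim bR$ and
\begin{align}
[\phi^g]_\lambda(z)&\sim[e^{i\bar A(z)\cdot y}\phi]_\lambda(z)&&\text{for }\lambda\le L^{-5/3},\label{eq:phase}\\
\lambda[W]_\lambda+\lambda[\phi^g]_\lambda&\la(L\lambda)^{2/5}+\lambda L^3R^2&&\text{for }\lambda\le\min(R,L^{-1}).\label{eq:weak}
\end{align}
\end{lemma}

\begin{proof}
The antisymmetric part of $\nabla\bar A(z_0)$ equals $\nabla B+O(1)$. By \eqref{eq:Abar} and Taylor's formula,
\[
|\bar A+\nabla g-B|(z)\lesssim1+L^3|z-z_0|^2.
\]
Together with \eqref{eq:Ahigh}, this proves the bound on $W$. It also shows that $|\bar A+\nabla g|\lesssim L^{5/3}$ within distance $R$. The time derivatives and the higher spatial derivatives of $g$ are $O(L^3)$. Hence, for $\lambda\le L^{-5/3}$, multiplication by $e^{\pm i(g+\bar A(z)\cdot y)}$ preserves test functions on $Q_\lambda(z)$ up to a constant. This proves \eqref{eq:phase}. Finally, \ref{H3} and \eqref{eq:pu} give $[\phi^g]_\lambda\lesssim\lambda^{-3/5}+L$, which implies the bound on $\phi^g$.
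\end{proof}

In the proofs of the next two lemmas, we work in the gauge $g$ with the model $Z(\xi,e^{-ig}\zeta)$. We drop the superscript and write $\bU=(B+\bW,\bphi)$ and $\bJ=-N_A(\bU)$. By \eqref{eq:J}, $\Rec\bJ=J$.

\subsection{Weak magnetic fields}

\begin{lemma}[Weak fields]\label{lem:weak}
Let $b\le4L^{2+2\eta}$ and $\rho_1=L^{-1-2\eta}$. Then, for all $\lambda\le\rho_1$,
\[
[\phi^g]_\lambda(z_0)\la L^{1-2\eta}+\lambda^{-1/2-\kappa},\qquad[J]_\lambda(z_0)\la L^{3-2\eta}(\rho_1/\lambda)^{5/2}.
\]
\end{lemma}

\begin{proof}
Let $R=L^{-1+2\eta}$ and $\rho=L^{-1-5\eta}$. In the first three steps, all estimates hold within distance $R$.

\emph{Step 1: The noise is a small perturbation.} Since $bR+L^3R^2\lesssim L^{1+4\eta}$, Lemma \ref{lem:gauge} gives $\lambda[U]_\lambda\la L^{-\eta}$ for $\lambda\le\rho$. Lemma \ref{lem:reg}(i) then gives $\rho\|\bU\|_\rho\la L^{-\theta}$. We separate the polynomial parts and write
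\[
\bU(z)=u(z)\mathbf 1+u'(z)\cdot\mathbf x+\bU^\circ(z),\qquad N(\bU)(z)=N(u,u')(z)\mathbf 1+\mathbf N^\circ(z).
\]
Here $N(u,u')$ denotes \eqref{eq:N} with $(U,\nabla U)$ replaced by $(u,u')$. We have $\rho|u|+\rho^2|u'|\le1$. Each term of $\mathbf N^\circ$ contains $\bU^\circ$ or $\nabla\bU^\circ$, so $\rho^2\|\mathbf N^\circ\|_{(\rho)}\la L^{-\theta}\|\bU^\circ\|_{(\rho)}$. As $\bU^\circ$ is a truncation of $\I(\Xi+\mathbf N^\circ)$, we obtain
\begin{equation}\label{eq:noise}
\|\bU^\circ\|_{(\rho)}+\rho^2\|\Xi+\mathbf N^\circ\|_{(\rho)}\lesssim\rho^{-1/2-\kappa}.
\end{equation}

\emph{Step 2: The mollified equation.} Let $\varepsilon=L^{-1/10}$ and $\widetilde U=(\widetilde A,\widetilde\phi)=\varrho_{\varepsilon\rho}*U$. We apply the first estimate in \eqref{eq:rec} to $\bU$ and to its source, and bound the non-polynomial parts by \eqref{eq:noise}. This yields
\begin{equation}\label{eq:moll}
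\rho|\widetilde U-u|+\rho^2|\nabla\widetilde U-u'|+\rho^3\big|(\partial_t-\Delta)\widetilde U-N(u,u')\big|
\la\varepsilon^{\gamma'}+\rho^{1/2-\kappa}\varepsilon^{-3}.
\end{equation}
In particular, the left-hand side is at most $L^{-1/50}$. Replacing $(u,u')$ by $(\widetilde U,\nabla\widetilde U)$ in $N$, we find
\[
\partial_t\widetilde\phi=\D_{\widetilde A}^2\widetilde\phi-i(\operatorname{div}\widetilde A)\widetilde\phi-|\widetilde\phi|^2\widetilde\phi+E,
\qquad|E|\lesssim\rho^{-3}L^{-1/50}\le L^{3-1/60}.
\]
The mass term has been included in $E$.

\emph{Step 3: The maximum principle.} By the Bochner formula, $v=|\widetilde\phi|^2$ satisfies
\[
(\partial_t-\Delta)v=-2|\D_{\widetilde A}\widetilde\phi|^2-2v^2+2\operatorname{Re}\big(\overline{\widetilde\phi}E\big)\le-v^2+CL^{4-1/45}.
\]
On $Q_{2R}(t,x)$, a large multiple of
\[
(t',y)\mapsto\frac1{t'-t+4R^2}+\frac{R^2}{(4R^2-|y-x|^2)^2}+L^{2-1/90}
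\]
is a supersolution which is infinite on the parabolic boundary. Hence $|\widetilde\phi|\lesssim R^{-1}+L^{1-1/180}\lesssim L^{1-2\eta}$. By \eqref{eq:moll}, the $\phi$-component of $u$ obeys the same bound.

For $\lambda\le\varepsilon\rho$, the estimates \eqref{eq:rec} and \eqref{eq:noise} now give $[\phi]_\lambda\la L^{1-2\eta}+\varepsilon\rho^{-1}+\lambda^{-1/2-\kappa}$. Using \eqref{eq:pu} for larger $\lambda$, we conclude that
\begin{equation}\label{eq:phiweak}
[\phi]_\lambda\la L^{1-2\eta}+\lambda^{-1/2-\kappa}\qquad\text{for all }\lambda\le\rho_1.
\end{equation}

\emph{Step 4: The current.} We now work within distance $\rho_1$. For $\lambda\le\rho_1$, Lemma \ref{lem:gauge} gives
\[
\lambda[U]_\lambda\la(L\rho_1)^{2/5}+L^3\rho_1^3+b\rho_1^2\lesssim L^{-4\eta/5}.
\]
Thus $\rho_1\|\bU\|_{\rho_1}\la L^{-\theta}$ by Lemma \ref{lem:reg}(i). Every term of $N_\phi$ contains $\phi$, so
\[
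\rho_1^2\|\Xi_\phi+N_\phi(\bU)\|_{\rho_1}\la\rho_1^{-1/2-\kappa}+L^{-\theta}\|\bphi\|_{\rho_1}.
\]
Lemma \ref{lem:reg}(ii) and \eqref{eq:phiweak} yield $\|\bphi\|_{\rho_1}\la L^{1-2\eta}$. Therefore
\[
\|\bJ\|_{\rho_1}\la\rho_1^{-1}\big(1+\|\bphi\|_{\rho_1}^2\big)\la L^{3-2\eta},
\]
and \eqref{eq:rec} completes the proof.
\end{proof}

\subsection{Strong magnetic fields}

\begin{lemma}[Strong fields]\label{lem:strong}
Let $b\ge L^{2+2\eta}$. Then, for all $\lambda\le2\lambda_*$,
\begin{equation}\label{eq:crudeJ}
[\phi^g]_\lambda(z_0)\la L^{4/5}+\lambda^{-1/2-\kappa},\qquad[J]_\lambda(z_0)\la L^{3+5\theta}+\lambda^{-2-2\kappa}.
\end{equation}
These bounds require only eight derivatives of the test function. Furthermore,
\begin{equation}\label{eq:gain}
|\varrho_{\lambda_*}*J(z_0)|\la L^{3-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
R=b^{-1/2}L^\theta,\qquad\rho=b^{-1/2}L^{-2\theta},\qquad\omega=L^{-2\eta/5},\qquad a=\rho^{-1/2-\kappa}.
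\]
Since $L^{2+2\eta}\le b\lesssim L^3$, we have
\[
\lambda_*\le R\le L^{-1},\quad L\rho\le L^{-\eta},\quad\rho bR=L^{-\theta},\quad a\le L^{4/5},\quad\rho^{-2-2\kappa}\le L^{3+5\theta}.
\]
All estimates below hold within distance $R$. There, $\lambda\|B\|_\lambda\lesssim L^{-\theta}$ for $\lambda\le\rho$.

\emph{Step 1: Preliminary bounds.} By Lemma \ref{lem:gauge}, $\lambda[W]_\lambda+\lambda[\phi]_\lambda\la\omega$ for $\lambda\le\rho$. Lemma \ref{lem:reg}(i) gives $\rho\|\bU\|_\rho\la L^{-\theta}$. As in Step 4 of the previous proof, Lemma \ref{lem:reg}(ii) then gives $\rho\|\bphi\|_\rho\la\omega$. Since $B$ is affine and independent of time, $\bW$ has source $\Xi_A-\bJ$, and
\[
\rho^3\|\Xi_A-\bJ\|_\rho\la\rho^{1/2-\kappa}+\omega^2+\rho^2.
\]
Lemma \ref{lem:schauder} thus yields
\begin{equation}\label{eq:small}
\rho\|\bW\|_\rho+\rho\|\bphi\|_\rho\la\omega.
\end{equation}

Let $\bX$ be the object from \ref{P3} associated with $(g,F,z_1)$. Its source $\bff$ satisfies $\lambda^2\|\bff\|_\lambda\la\lambda^{-1/2-\kappa}+L^{-\theta}\|\bX\|_\lambda$ for $\lambda\le\rho$. Applying first (i) and then (ii) of Lemma \ref{lem:reg}, we obtain
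\begin{equation}\label{eq:Xmod}
\|\bX\|_\rho\la a.
\end{equation}

\emph{Step 2: The scalar field follows the covariant object.} The remainder $\bpsi=\bphi-\bX$ has source $2iB\cdot\nabla\bpsi-|B|^2\bpsi+\mathbf E$, where
\[
\mathbf E=2i\bW\cdot\D_B\bphi-|\bW|^2\bphi-|\bphi|^2\bphi+m_\phi\bphi.
\]
By \eqref{eq:prod} and \eqref{eq:small}, $\rho^2\|\mathbf E\|_\rho\la\omega\|\bphi\|_\rho$. Reconstruction commutes with derivatives and with multiplication by smooth functions. Hence $\psi=\Rec\bpsi$ solves $(\partial_t-\D_B^2)\psi=\Rec\mathbf E$.

We have $L^{15\theta}\omega\le L^{-\eta/3}$, and Step 1 gives $\|\bpsi\|_\rho\le L^3$. Lemma \ref{lem:landau} therefore yields
\[
[\psi]_\rho(z)\la1+L^{-\eta/3}\|\bphi\|_{\rho,Q_{2R}(z)}.
\]
We insert this into Lemma \ref{lem:reg}(ii). Using $\bphi=\bX+\bpsi$, \eqref{eq:Xmod}, and $1\le L^{-\eta/3}a$, we get
\[
\|\bpsi\|_\rho(z)\la L^{-\eta/3}\big(a+\|\bpsi\|_{\rho,Q_{3R}(z)}\big).
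\]
After $\lceil9/\eta\rceil$ iterations, it follows that
\begin{equation}\label{eq:psi}
\|\bpsi\|_\rho\la L^{-\eta/3}a,\qquad\|\bphi\|_\rho\la a.
\end{equation}

\emph{Step 3: The current.} We decompose
\[
\bJ-\bJ_X=\Im\big(\overline\bpsi\,\D_B\bphi+\overline\bX\,\D_B\bpsi\big)+\bW|\bphi|^2-m_A(B+\bW).
\]
By \eqref{eq:prod} and \eqref{eq:small}--\eqref{eq:psi},
\[
\|\bJ\|_\rho\la\rho^{-2-2\kappa},\qquad\|\bJ-\bJ_X\|_\rho\la L^{-\eta/3}\rho^{-2-2\kappa}.
\]
The bounds \eqref{eq:crudeJ} now follow from \eqref{eq:rec}, combined with \eqref{eq:pu} when $\lambda>\rho$. In the same way,
\[
|\varrho_{\lambda_*}*(J-J_X)(z_1)|\la L^{-\eta/3}\min(\rho,\lambda_*)^{-2-2\kappa}\le L^{3+5\theta-\eta/3}\le L^{3-\theta}.
\]
Together with \ref{P3}, this proves \eqref{eq:gain} at the point $z_1$. Finally, $\varrho_{\lambda_*}(z_0-\cdot)-\varrho_{\lambda_*}(z_1-\cdot)$ is $O(L^{-8})$ times a test function on $Q_{2\lambda_*}(z_0)$. By \eqref{eq:crudeJ}, we may replace $z_1$ with $z_0$.
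\end{proof}

\subsection{Proof of Proposition \ref{prop:improve}}\label{sec:proofimprove}

Let $z=(\bar t,x)$. At least one of Lemmas \ref{lem:weak} and \ref{lem:strong} applies with base point $z$. With \eqref{eq:phase}, it gives for $\lambda\le L^{-5/3}$ that
\[
[e^{i\bar A(z)\cdot y}\phi]_\lambda(z)\la L^{1-2\eta}+\lambda^{-1/2-\kappa}\lesssim L^{-2\eta}\lambda^{-3/5}.
\]
This improves \ref{H3}. It remains to show that
\begin{equation}\label{eq:goal}
[J]_\lambda(z)\la L^{3-\theta}(L\lambda)^{-5/2}\qquad\text{for }\lambda\le L^{-1}.
\end{equation}

By \eqref{eq:Abar}, the affine Taylor polynomials of $\bar A$ at two points of $Q_{3/L}(z)$ differ by $O(L)$ on this cylinder. Their slopes thus differ by $O(L^2)$. Consequently, either $b\le4L^{2+2\eta}$ at all points of $Q_{3/L}(z)$, or $b\ge L^{2+2\eta}$ at all of them.

In the first case, \eqref{eq:goal} follows from Lemma \ref{lem:weak} and, for $\lambda>\rho_1$, from \eqref{eq:pu}.

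In the second case, \eqref{eq:pu} extends the bound on $J$ in \eqref{eq:crudeJ} to all $\lambda\le2L^{-1}$. This implies \eqref{eq:goal} for $\lambda\le L^{-5/4}$, since then $(L\lambda)^{-5/2}\ge L^{5/8}$. Now let $L^{-5/4}<\lambda\le L^{-1}$, and let $\varphi$ be a test function on $Q_\lambda(z)$. With $\check\varrho(w)=\varrho_{\lambda_*}(-w)$, we write
\[
\langle J,\varphi\rangle=\langle\varrho_{\lambda_*}*J,\varphi\rangle+\langle J,\varphi-\check\varrho*\varphi\rangle.
\]
The first term is $\la L^{3-\theta}$ by \eqref{eq:gain}. The function $\varphi-\check\varrho*\varphi$ is $O(\lambda_*/\lambda)=O(L^{-1/5})$ times a test function on $Q_{2\lambda}(z)$ with nine controlled derivatives. By \eqref{eq:crudeJ}, the second term is $\la L^{3+5\theta-1/5}$. This proves \eqref{eq:goal}. \qed

\section{Decay estimates}

\subsection{Decay on unit time-scales}

We now close the continuity argument and show that the parameter $L$ can be halved in time $T$.

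\begin{proposition}[Propagation and decay]\label{prop:decay}
Let $\mathcal E(L,s,n)$ hold and let $2L^{-1}\le s<T_*$. Suppose that $\mathcal H_L$ holds on $[s-L^{-1},s]$, and that
\[
\|\nabla^2\bar A_L(s)\|_{L^\infty}\le\tfrac12L^3,\qquad\|\bar A_L(s)-2\pi n\|_{L^\infty}\le L^4.
\]
\begin{enumerate}[label=(\roman*)]
\item We have $T_*>s+T$. On $[s,s+T]$, the hypothesis $\mathcal H_L$ holds and $|\bar A_L-2\pi n|\le2L^4$.
\item On $[s+T/2,s+T]$, the hypothesis $\mathcal H_{L/2}$ holds and $|\nabla^2\bar A_{L/2}|\le\frac12(L/2)^3$.
\end{enumerate}
\end{proposition}

We first check that the continuity hypothesis controls the solution in a fixed gauge.

\begin{lemma}[Crude bound]\label{lem:crude}
Let $\mathcal E(L,s,n)$ hold, and let $t\in[s-2,s+T]$ satisfy $2L^{-1}\le t<T_*$. Suppose that $\mathcal H_L$ holds on $[t-L^{-1},t]$ and that $\|\bar A(t)-2\pi n\|_{L^\infty}\le2L^4$. Then, for $\rho=L^{-10}$ and all $x$,
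\[
\|\bU^{g_n}\|_\rho(t,x)\le L^{10}.
\]
\end{lemma}

\begin{proof}
On $Q_{C\rho}(t,x)$, we have $|\bar A+\nabla g_n|\lesssim L^4$ by \eqref{eq:Abar}. At scales $\lambda\le\rho$, the phase in \ref{H3} can therefore be replaced by $e^{-ig_n}$. Together with \eqref{eq:Ahigh}, this gives $\lambda[U^{g_n}]_\lambda\la\lambda L^4+(L\lambda)^{2/5}\lesssim L^{-3}$. We conclude by Lemma \ref{lem:reg}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
\emph{Step 1: The connection.} Suppose that $\mathcal H_L$ holds on $[s-L^{-1},t]$, where $s\le t\le s+T$ and $t<T_*$. By \eqref{eq:Abar}, $|\bar A-2\pi n|\le L^4+CL^3\le2L^4$ on $[s,t]$. Proposition \ref{prop:improve} thus improves \ref{H2} and \ref{H3} on $[s,t]$.

In particular, $f=\varrho_{1/L}*(\xi-J)$ satisfies $|f|+L^{-1}|\nabla f|\lesssim L^{3-\theta/2}$ there. Hence
\[
\|\nabla^2e^{r\Delta}f\|_{L^\infty}\lesssim L^{3-\theta/2}\min(Lr^{-1/2},r^{-1}).
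\]
Duhamel's formula for $(\partial_t-\Delta)\bar A=f$ gives
\begin{equation}\label{eq:duh}
\|\nabla^2\bar A(t)\|_{L^\infty}\le\|e^{(t-s)\Delta}\nabla^2\bar A(s)\|_{L^\infty}+CL^{3-\theta/2}\log L\le\tfrac34L^3.
\end{equation}
Thus all three conditions of $\mathcal H_L$ hold at time $t$ with a factor $\frac34$.

\emph{Step 2: The continuity argument.} By \ref{L2}, $J$ and $\phi$ have local regularities $-2-2\kappa>-\frac52$ and $-\frac12-\kappa>-\frac35$ on $(0,T_*)$. The best constants in \ref{H1}--\ref{H3} are therefore continuous functions of time.

Let $t_{\max}$ be the supremum of the times $t$ allowed in Step 1. If $t_{\max}=T_*$, then Lemma \ref{lem:crude} bounds the $\mathcal D^\gamma$-norm of $\bU^{g_n}$ on $[s,T_*)$, which contradicts \ref{L3} and \ref{L4}. Hence $t_{\max}<T_*$. By continuity, Step 1 applies at $t_{\max}$, and its strict improvement forces $t_{\max}=s+T$. This proves (i).

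\emph{Step 3: Halving $L$.} Let $t\in[s+T/2,s+T]$. We have
\[
\bar A_{L/2}-\bar A_L=-k_{2/L}*(\xi-J).
\]
This function is $O(L)$, and its second derivatives are $O(L^{3-\theta/2})$. By \eqref{eq:T} and \eqref{eq:duh},
\[
\|\nabla^2\bar A_{L/2}(t)\|_{L^\infty}\le2^{-6}L^3+CL^{3-\theta/2}\log L\le\tfrac12(L/2)^3.
\]
By \eqref{eq:pu}, passing from $L$ to $L/2$ in \ref{H2} and \ref{H3} costs only a constant. For \ref{H3}, we also use that $|\bar A_{L/2}(z)-\bar A_L(z')|\lesssim L^{4/3}$ when $|z-z'|\lesssim L^{-5/3}$, so the change of phase preserves test functions up to a constant. The factor $L^{-\theta/2}$ from Proposition \ref{prop:improve} absorbs these constants. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Global existence.} Fix a rational $s>0$ and suppose that $T_*>s$. On $[s/4,s]$, \ref{L2} gives $U\in\mathcal C^{-1/2-\kappa}$ and $J\in\mathcal C^{-2-2\kappa}$. On $[s/2,s]$, it follows that $|\bar A_L|=O(L^{1/2+\kappa})$ and $|\nabla^2\bar A_L|=O(L^{5/2+\kappa})$, with random constants. In particular, the phase in \ref{H3} is harmless. Hence, for all sufficiently large $L$,
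\begin{equation}\label{eq:start}
\mathcal H_L\text{ holds on }[s/2,s],\qquad\|\nabla^2\bar A_L(s)\|_{L^\infty}\le\tfrac12L^3,\qquad\|\bar A_L(s)\|_{L^\infty}\le L^4.
\end{equation}
By Lemma \ref{lem:prob} and the Borel-Cantelli lemma, $\mathcal E(L,s,0)$ almost surely holds for all large dyadic $L$. Proposition \ref{prop:decay} then shows that $T_*>s+T$ almost surely on $\{T_*>s\}$. This is true for all rational $s>0$, and $T_*>0$. Therefore $T_*=\infty$ almost surely.

\smallskip
\emph{Uniform-in-time bounds.} For $k\ge1$, let $s_k=kT$. Let $M_k\ge1$ be the least dyadic number such that, for all dyadic $L\ge M_k$,
\[
\mathcal H_L\text{ holds on }[s_k-T/2,s_k]\qquad\text{and}\qquad\|\nabla^2\bar A_L(s_k)\|_{L^\infty}\le\tfrac12L^3.
\]
As in \eqref{eq:start}, $M_1$ is almost surely finite.

Let $n_{k,L}\in\Z^3$ be the componentwise integer part of $(2\pi)^{-1}\bar A_L(s_k-T/2,0)$. It is $\mathcal F_{s_k-T/2}$-measurable. Let $\Lambda_k\ge L_0$ be the least dyadic number such that $\mathcal E(L,s_k,n_{k,L})$ holds for all dyadic $L\ge\Lambda_k$. By Lemma \ref{lem:prob},
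\begin{equation}\label{eq:Lambda}
\sup_{k\ge1}\E[\Lambda_k^q]\le C_q\qquad\text{for all }q\ge1,
\end{equation}
uniformly in $U_0$.

Set $L_k=\max(M_k,\Lambda_k)$ and let $L\ge L_k$. On $[s_k-T/2,s_k]$, the estimate \eqref{eq:Abar} gives $|\bar A_L-2\pi n_{k,L}|\le CL^3\le L^4$. Thus Proposition \ref{prop:decay} applies at time $s_k$ for every such $L$. Its second part shows that $M_{k+1}\le L_k/2$. By induction,
\begin{equation}\label{eq:rec2}
L_k\le2^{1-k}M_1+\sum_{j=1}^k2^{j-k}\Lambda_j.
\end{equation}

We apply Lemma \ref{lem:crude} with $L=L_k$ at all times in $[s_k-2,s_{k+1}]$. Together with \eqref{eq:rec} and \eqref{eq:pu}, it gives
\[
\tn{U}_t\le L_k^{11}\qquad\text{for }t\in[s_k,s_{k+1}].
\]
For $t\in[s_k,s_{k+1})$, define $\mathcal Y(t)=\big(2\sum_{j\le k}2^{j-k}\Lambda_j\big)^{11}$, and let $\mathcal Y=0$ on $[2,T)$. The moment bounds follow from \eqref{eq:Lambda} and Minkowski's inequality. By \eqref{eq:rec2}, $\tn{U}_t\le(2^{2-k}M_1)^{11}+\mathcal Y(t)$. Since $\sup_{2\le t\le T}\tn{U}_t$ is almost surely finite, this proves (ii) with $c=11(\log2)/T$. \qed

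\appendix

\section{The interior Schauder estimate}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:schauder}]
We rescale parabolically to $\rho=1$ and normalize the right-hand side to be one. Let $v=\Rec\bv$, and let $\bff_-$ be the part of $\bff$ of degree less than $\gamma-2$.

For a symbol $\tau$ of degree $\beta<\gamma-2$, the difference $(\partial_t-\Delta)\Pi_w\I\tau-\Pi_w\tau$ is a function of size $\la1$ near $w$. Indeed, the Taylor polynomial subtracted in $\Pi_w\I\tau$ is affine in $x$ and independent of $t$. Before rescaling, the difference is therefore the convolution of $\Pi_w\tau$ with a fixed smooth function. Rescaling multiplies it by $\rho^{-\beta}\le1$.

\emph{Step 1: A pointwise expansion.} For $w\in Q_1(z)$, let
\[
G_w=v-\Pi_w\I\bff_-(w),\qquad E_w=(\partial_t-\Delta)G_w.
\]
By \eqref{eq:rec}, \eqref{eq:pu}, and the previous paragraph, $[E_w]_\lambda(w)\la\lambda^{\gamma-2}$ for $\lambda\le5$. We use \eqref{eq:dec} to write
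\[
G_w=\varrho_1*G_w+\sum_{\mu\le1}k_\mu*E_w.
\]
The first term and its derivatives are $\la1$ on $Q_4(w)$. On $Q_\mu(w)$, the derivatives of $k_\mu*E_w$ of parabolic order $j$ are $\la\mu^{\gamma-j}$. For $\mu\le\lambda\le4$, we also have $[k_\mu*E_w]_\lambda(w)\la\mu^2\lambda^{\gamma-2}$.

Let $P_w$ be the sum of the first-order spatial Taylor polynomials at $w$ of all these terms. Since $\gamma>1$, the sum converges, and its coefficients are $\la1$. Since $1<\gamma<2$, we obtain for $\lambda\le4$ that
\[
[G_w-P_w]_\lambda(w)\la\lambda^2+\sum_{\mu\ge\lambda}\lambda^2\mu^{\gamma-2}+\sum_{\mu<\lambda}\big(\mu^2\lambda^{\gamma-2}+\mu^\gamma+\lambda\mu^{\gamma-1}\big)\lesssim\lambda^\gamma.
\]
As $\bv\in\mathcal D^\gamma$, the reconstruction theorem gives the same decay, with some finite constant, when $P_w$ is replaced by the polynomial part of $\bv(w)$. The two affine functions therefore coincide. We have shown that
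\begin{equation}\label{eq:point}
\|\bv(w)\|_{(1)}\la1,\qquad[v-\Pi_w\bv(w)]_\lambda(w)\la\lambda^\gamma\quad\text{for }\lambda\le4.
\end{equation}

\emph{Step 2: Increments.} Let $w,w'\in Q_1(z)$, $d=|w-w'|$, and $\tau=\bv(w)-\Gamma_{ww'}\bv(w')$. The non-polynomial part of $\tau$ is $\I(\bff_-(w)-\Gamma_{ww'}\bff_-(w'))$. Since $\bff\in\mathcal D^{\gamma'}$ and $\gamma'>\gamma-2$, its component of degree $\beta$ is $\la d^{\gamma-\beta}$.

Let $Q$ be the cylinder of radius $d$ at the earlier of the two points. It lies in $Q_{2d}(w)\cap Q_{2d}(w')$. By \eqref{eq:point}, $\Pi_w\tau=\Pi_w\bv(w)-\Pi_{w'}\bv(w')$ is $\la d^\gamma$ on test functions on $Q$. The non-polynomial part obeys the same bound, and hence so does the remaining affine function. Its constant coefficient is therefore $\la d^\gamma$, and its slope is $\la d^{\gamma-1}$. This completes the proof.
\end{proof}

\begin{thebibliography}{BCCKM26}

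\bibitem[AHS78]{AHS78} J. Avron, I. Herbst, and B. Simon. Schr\"odinger operators with magnetic fields. I. General interactions. \emph{Duke Math. J.} 45 (1978).

\bibitem[Ba82]{B82} T. Ba{\l}aban. (Higgs)$_{2,3}$ quantum fields in a finite volume. I, II. \emph{Comm. Math. Phys.} 85, 86 (1982).

\bibitem[BCCKM26]{BCCKM26} N. Barashkov, A. Chandra, I. Chevyrev, A. Koller, and A. Mohamed. A variational approach for the 2D Abelian Yang-Mills-Higgs measure. arXiv:2609.21972.

\bibitem[BC24]{BC24} B. Bringmann and S. Cao. Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions. arXiv:2403.16878.

\bibitem[BCHZ26]{BCHZ26} B. Bringmann, S. Cao, M. Hairer, and W. Zhao. Construction of the 2D non-Abelian Yang-Mills-Higgs measure via stochastic quantisation. arXiv:2611.03640.

\bibitem[BCCH21]{BCCH21} Y. Bruned, A. Chandra, I. Chevyrev, and M. Hairer. Renormalising SPDEs in regularity structures. \emph{J. Eur. Math. Soc.} 23 (2021).

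\bibitem[BHZ19]{BHZ19} Y. Bruned, M. Hairer, and L. Zambotti. Algebraic renormalisation of regularity structures. \emph{Invent. Math.} 215 (2019).

\bibitem[CCHS22]{CCHS22} A. Chandra, I. Chevyrev, M. Hairer, and H. Shen. Langevin dynamic for the 2D Yang-Mills measure. \emph{Publ. Math. IH\'ES} 136 (2022).

\bibitem[CCHS24]{CCHS24} A. Chandra, I. Chevyrev, M. Hairer, and H. Shen. Stochastic quantisation of Yang-Mills-Higgs in 3D. \emph{Invent. Math.} 237 (2024), 541--696.

\bibitem[CH16]{CH16} A. Chandra and M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

\bibitem[CG25]{CG25} I. Chevyrev and M. Gubinelli. Large field problem in coercive singular PDEs. arXiv:2510.20716.

\bibitem[CQS26]{CQS26} I. Chevyrev, Y. Qu, and H. Shen. Scaling limit of the 3D abelian Yang-Mills Langevin dynamics. arXiv:2608.27828.

\bibitem[CS23]{CS23} I. Chevyrev and H. Shen. Invariant measure and universality of the 2D Yang-Mills Langevin dynamic. arXiv:2302.12160.

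\bibitem[CS26]{CS26} I. Chevyrev and H. Shen. Uniqueness of gauge covariant renormalisation of stochastic 3D Yang-Mills-Higgs. \emph{Arch. Ration. Mech. Anal.} 250 (2026), no. 11.

\bibitem[ES26]{ES26} S. Esquivel and F. Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.

\bibitem[GP99]{GP99} T. Giorgi and D. Phillips. The breakdown of superconductivity due to strong fields for the Ginzburg-Landau model. \emph{SIAM J. Math. Anal.} 30 (1999).

\bibitem[Ha14]{H14} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem[HR24]{HR24} M. Hairer and T. Rosati. Global existence for perturbations of the 2D stochastic Navier-Stokes equations with space-time white noise. \emph{Ann. PDE} 10 (2024).

\bibitem[HZ24]{HZ24} M. Hairer and W. Zhao. Ergodicity of 2D singular stochastic Navier-Stokes equations. arXiv:2411.03482.

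\bibitem[He26]{He26} Z. He. An FBSDE approach to the two-dimensional Abelian-Higgs model. arXiv:2611.16875.

\bibitem[Ki86]{K86} C. King. The U(1) Higgs model. I, II. \emph{Comm. Math. Phys.} 102, 103 (1986).

\bibitem[MoW20]{MW20} A. Moinat and H. Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem[MW17]{MW17} J.-C. Mourrat and H. Weber. The dynamic $\Phi^4_3$ model comes down from infinity. \emph{Comm. Math. Phys.} 356 (2017).

\bibitem[SS26]{SS26} J. Sauer and R. Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.

\bibitem[Sh21]{S21} H. Shen. Stochastic quantization of an Abelian gauge theory. \emph{Comm. Math. Phys.} 384 (2021).

\end{thebibliography}

\end{document}
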